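\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Mr}{M_{\rm reg}}
\newcommand{\WF}{{\rm WF}}
\def\pa{\partial}
\def\ha{\frac{1}{2}}
\def\ve{\varepsilon}
\newenvironment{proof}{\noindent{\it Proof.--} }{\hfill$\square$\medskip}

\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]

\begin{document}

\title{On classical and quantum completeness of generic operators on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Throughout the paper, $X$ is a closed connected manifold of dimension $n\geq 2$ carrying a smooth density, and $P$ is a symmetric operator of order $m$ with domain $C^\infty(X)\subset L^2(X)$. Its principal symbol $p$ belongs to a space $\cS$. We treat two settings at the same time:
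\begin{itemize}
\item[(D)] $P$ is a differential operator and $m\geq 2$. Then $\cS$ consists of the smooth real functions on $T^\star X$ which are homogeneous polynomials of degree $m$ on each fibre.
\item[($\Psi$)] $P$ is a classical pseudo-differential operator of real order $m>1$. Then $\cS$ consists of all smooth real functions on $T^\star X\setminus 0$ which are positively homogeneous of degree $m$.
\end{itemize}
We fix a Riemannian metric and denote by $S$ its unit cosphere bundle. We give $\cS$ the topology of $C^1$ convergence on $S$. In case (D), this is the $C^1$ convergence of the top order coefficients.

\begin{defi}
The operator $P$ is {\rm quantum complete} if it is essentially self-adjoint (ESA), that is, if the domain $D(\bar P)$ of its closure equals $D(P^\star)=\{u\in L^2~|~Pu\in L^2\}$.

A {\rm Hamiltonian} of $P$ is a real function $h\in C^\infty(T^\star X)$ such that $h-p$ is a symbol of order $m-1$ for $|\xi|\geq1$. Once $h$ is chosen, $P$ is {\rm classically complete} if the Hamiltonian flow of $h$ is defined for all times.
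\end{defi}
The usual choices for $h$ are $p$ itself and the sum of $p$ and the sub-principal symbol. Our results hold for every choice.

An elliptic operator is complete in both senses, because $D(P^\star)=H^m$ and the level sets of $h$ are compact. Colin de Verdi\`ere and Le Bihan \cite{CLB} conjectured that the two properties are equivalent on closed manifolds. They proved that both fail for generic Lorentzian Laplacians on the 2-torus, and they asked for extensions to higher dimensions and to operators of principal type.

{\bf What happens for a generic operator, in any dimension and of any order?} Here is our answer.

\begin{theo}\label{theo:main}
There is an open subset $\cT$ of $\cS$, whose closure is the set of all non-elliptic symbols, with the following property. If the principal symbol of a symmetric operator $P$ lies in $\cT$, then
\begin{enumerate}
\item every Hamiltonian of $P$ has a non-empty open set of incomplete trajectories;
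\item $P$ is not ESA, and $D(P^\star)/D(\bar P)$ has infinite dimension.
\end{enumerate}
\end{theo}

Thus the conjecture is true generically, and its stable version is true for every symbol:

\begin{coro}\label{coro:main}
1) For a $C^1$-open and dense set of principal symbols, and arbitrary lower order terms, classical completeness, quantum completeness and ellipticity are equivalent.

2) For every $p\in\cS$, the following are equivalent: all symmetric operators with principal symbol close enough to $p$ are classically complete; all of them are quantum complete; $p$ is elliptic.
\end{coro}

For Laplacians we obtain the following statement, whose classical part seems to be new as well.

\begin{theo}\label{theo:lor}
Among the smooth metrics of a given indefinite signature on $X$, for instance the Lorentzian ones, there is a $C^1$-open and dense set of metrics $g$ such that
\begin{enumerate}
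\item $g$ has incomplete null, timelike and spacelike geodesics;
\item both deficiency indices of $\Box_g$ are infinite.
\end{enumerate}
\end{theo}

The topology matters. The set $\cT$ is open in the $C^\infty$ topology too, but we prove density only in the $C^1$ topology. In case ($\Psi$) with $n\geq3$, our set $\cT$ is not $C^2$-dense among non-elliptic symbols (Remark \ref{rem:sharp}). We make no claim about the non-elliptic symbols outside $\cT$.

We now review earlier work. On the 2-torus, generic geodesic incompleteness goes back to Carri\`ere and Rozoy \cite{CR}, and generic failure of ESA is proved in \cite{CLB} for the $C^\infty$ topology. These arguments rest on the dynamics of circle diffeomorphisms. On the circle, the conjecture is established in \cite{CLB} for order 2 when the leading coefficient has zeroes of finite order, and by Taira \cite{Ta} for operators of real principal type. Taira also describes the obstacles to his WKB construction in higher dimensions: the radial set may be singular, and the transport equation may have no solution. Theorem \ref{theo:trap} below uses neither a smooth radial set nor a transport equation on it. For the instability of geodesic completeness, see \cite{BE}. For ESA of wave operators, see \cite{NT,Va20} and the counterexample \cite{Ka} in the non-compact case, and \cite{MO} for compact locally symmetric spaces. We know of no previous genericity result for either kind of completeness on closed manifolds of dimension $n\geq3$.

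The proof has three steps. We show that a region of phase space in which trajectories are trapped and accelerated destroys both kinds of completeness. We then create a closed null orbit by a small perturbation. Finally we make this orbit attracting.

Several ideas are borrowed. The estimates of Section \ref{sec:trap} are the radial estimates of Melrose \cite{Me}, Vasy \cite{Va13} and Dyatlov and Zworski \cite{DZ}. The role of attractors at infinity was shown by Colin de Verdi\`ere and Saint-Raymond \cite{CS} for operators of order $0$. Closing a geodesic by a perturbation along a thin tube comes from Rifford's $C^1$ closing lemma \cite{Ri} for Riemannian metrics. In our setting the orbit has to stay on $\{p=0\}$ and there is no finite invariant volume, so we obtain the closed curve from an accessibility argument in the spirit of Krener \cite{Kr}. The control of the linearized return map is a variant of Franks' lemma for geodesic flows \cite{CP}.

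\section{General facts on the flow at infinity}

\subsection{The reduced flow}

We identify $S$ with the space of rays in $T^\star X\setminus0$, and functions on $S$ with homogeneous functions of degree $0$. Let $\pi:S\to X$ be the projection and $\alpha$ the restriction of $\xi\cdot dx$ to $S$.

Let $H_p=\pa_\xi p\cdot\pa_x-\pa_xp\cdot\pa_\xi$. The vector field $|\xi|^{1-m}H_p$ commutes with dilations. It therefore induces a vector field $W$ on $S$, whose flow we denote by $\varphi_t$. We put
\[ \kappa=|\xi|^{-m}H_p|\xi|,\qquad v=\pa_\xi p=d\pi(W),\qquad M=\{z\in S~|~p(z)=0\}. \]
Thus $\kappa$ is the growth rate of $|\xi|$. On $M$ we have $\langle\xi,v\rangle=0$, and $dp\neq0$ wherever $W\neq0$. Moreover
\begin{equation}\label{equ:conf}
Wp=-m\kappa p\ \text{ on }S,\qquad
\varphi_t^\star\alpha=\exp\Big(-\int_0^t\kappa\circ\varphi_s\,ds\Big)\,\alpha\ \text{ on }M.
\end{equation}
The first identity follows from $H_pp=0$. For the second, note that on $\{p=0\}$ the field $|\xi|^{1-m}H_p$ is the Hamiltonian field of $|\xi|^{1-m}p$. This function has degree $1$, so its flow preserves $\xi\cdot dx$.

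\subsection{Traps}

\begin{defi}
A {\rm trap} for $p$ is a pair $(F,w)$, with $F\in C^\infty(S,\R)$ and $w$ smooth, positive and homogeneous of degree $1$ on $T^\star X\setminus0$, such that
\begin{enumerate}
\item $WF>0$ on $\{F=0\}$;
\item $H_pw>0$ on $\{F\geq0\}$;
\item $M$ meets $\{F=0\}$.
\end{enumerate}
We denote by $\cT$ the set of $p\in\cS$ such that $p$ or $-p$ has a trap.
\end{defi}

\begin{lemm}\label{lemm:open}
The set $\cT$ is open and contains no elliptic symbol.
\end{lemm}
\begin{proof}
The first two conditions are strict inequalities on compact sets of rays, and they involve only first derivatives of $p$. At a point of $M\cap\{F=0\}$, the vector $W$ is tangent to $M$ and transverse to $\{F=0\}$. The two hypersurfaces are therefore transverse there, and their intersection persists under small perturbations. The last assertion follows from condition 3.
\end{proof}

\subsection{Attracting orbits}\label{ss:attr}

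Let $\gamma\subset M$ be a zero of $W$ or a closed orbit. We call $\gamma$ {\it attracting} if it is linearly asymptotically stable in $S$ and the mean value of $\kappa$ on $\gamma$ is positive.

\begin{lemm}\label{lemm:attr}
If $p$ has an attracting zero or closed orbit, then $p$ has a trap.
\end{lemm}
\begin{proof}
Let $d$ be the distance to $\gamma$. Choose $T$ so that $d\circ\varphi_T\leq d/2$ near $\gamma$, and put $Q=\int_0^Td^2\circ\varphi_t\,dt$. Near $\gamma$, the function $Q$ is smooth and comparable to $d^2$, and $WQ\leq-\frac34d^2$. For small $c>0$, let $F$ be equal to $c-Q$ near the small neighbourhood $\{Q\leq c\}$ of $\gamma$, and negative elsewhere. This gives condition 1.

Choose $f\in C^\infty(S)$ such that $\kappa+Wf$ is constant on $\gamma$. The constant is the mean value of $\kappa$, so $w=e^f|\xi|$ satisfies condition 2 for small $c$.

Finally $dp\neq0$ on $\gamma$, so $M$ is a manifold of dimension $2n-2\geq2$ near $\gamma$. It contains a path which leaves $\gamma$, and this path crosses $\{F=0\}$ if $c$ is small.
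\end{proof}

Let us compute the multipliers of a closed orbit $\gamma\subset M$ of period $T$. Put
\[ \rho=\int_0^T\kappa(\gamma(t))\,dt,\qquad N_t=(T_{\gamma(t)}M\cap\ker\alpha)/\R W. \]
The space $N_t$ has dimension $2n-4$ and is symplectic for $d\alpha$. By (\ref{equ:conf}), the linearized return map preserves the flag $N_0\subset TM/\R W\subset TS/\R W$. It acts on the two one-dimensional quotients by $e^{-\rho}$ and $e^{-m\rho}$, and on $N_0$ by $e^{-\rho/2}R$ with $R$ symplectic. Hence
\begin{equation}\label{equ:crit}
\gamma\text{ is attracting if }\rho>0\text{ and the spectral radius of }R\text{ is }<e^{\rho/2}.
\end{equation}

\section{Operators having a trap}\label{sec:trap}

\subsection{Main result}

\begin{theo}\label{theo:trap}
If the principal symbol of $P$ lies in $\cT$, then conclusions 1 and 2 of Theorem \ref{theo:main} hold.
\end{theo}

The conclusions are the same for $P$ and $-P$, so we assume that $p$ has a trap $(F,w)$. Multiplying $F$ by a large constant, we may assume that
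\[ WF>0\ \text{ on }\{|F|\leq4\},\qquad H_pw>0\ \text{ on }\{F\geq-4\}. \]

\subsection{Classical incompleteness}\label{ss:class}

For any Hamiltonian $h$ of $P$,
\[ H_hF=|\xi|^{m-1}WF+O(|\xi|^{m-2}),\qquad H_hw=H_pw+O(|\xi|^{m-1}). \]
Hence, if $w_0$ is large, the region $\{F\geq0,~w\geq w_0\}$ is forward invariant, and $\dot w\geq cw^m$ in it for some $c>0$. Since $m>1$, all trajectories starting in this region blow up in finite time.

\subsection{Two estimates}

We write $\|\cdot\|_s$ for the norm of $H^s$ and put $\mu=(m-1)/2>0$. For integers $|j|\leq3$, we choose self-adjoint operators $B_j$ of order $0$ with
\[ \WF(B_j)\subset\{F>j-1\},\qquad \WF({\rm Id}-B_j)\subset\{F<j\}. \]
Let $\chi_j$ be a smooth non-decreasing function, equal to $0$ on $]-\infty,j]$ and to $1$ on $[j+1,\infty[$. For $0\leq\tau<\sigma$ and $\ve\in[0,1]$, let $A_\ve$ be a symmetric quantization of the symbol given, for large $|\xi|$, by
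\[ a_\ve=\chi_j(F)\,w^\sigma(1+\ve w)^{-\tau}. \]
This family is bounded in order $\sigma$ and is uniformly microsupported in $\{F\geq j\}$.

\begin{lemm}
Let $|j|\leq2$ and $s=\sigma+\mu$. For every $K$, there is a constant $C$, independent of $\ve$, such that for all $f\in C^\infty(X)$
\begin{align}
\|A_\ve f\|_\mu&\leq C\big(\|A_\ve Pf\|_{-\mu}+\|B_jf\|_{s-1/2}+\|f\|_{-K}\big),\label{equ:E1}\\
\|B_jf\|_s&\leq C\big(\|B_{j-1}Pf\|_{s-m+1}+\|f\|_{-K}\big).\label{equ:E2}
\end{align}
\end{lemm}
\begin{proof}
Since $\chi_j'(F)H_pF\geq0$, we have
\[ H_p(a_\ve^2)\geq2(\sigma-\tau)\frac{H_pw}{w}\,a_\ve^2\geq c|\xi|^{2\mu}a_\ve^2 \]
with $c>0$ independent of $\ve$. The left-hand side is the principal symbol of $i[P,A_\ve^2]$, which has order $2s$. The sharp G\aa rding inequality gives, for some $c'>0$,
\[ \langle i[P,A_\ve^2]f,f\rangle\geq c'\|A_\ve f\|_\mu^2-C\|B_jf\|_{s-1/2}^2-C\|f\|_{-K}^2 .\]
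As $P$ is symmetric, the left-hand side is at most $C\|A_\ve Pf\|_{-\mu}\|A_\ve f\|_\mu$. This proves (\ref{equ:E1}).

Every point of $\WF(B_j)$ is carried by the flow into $\{F\geq j+1\}$, where $A_0$ is elliptic. On the way it stays in $\{F>j-1\}$, where $B_{j-1}$ is elliptic. The propagation of singularities estimate (\cite{DZ}, Appendix E.4) therefore gives
\[ \|B_jf\|_s\leq C\big(\|A_0f\|_\mu+\|B_{j-1}Pf\|_{s-m+1}+\|f\|_{-K}\big). \]
We insert (\ref{equ:E1}) with $\ve=0$. The term $\|B_jf\|_{s-1/2}$ is then absorbed by interpolation between $H^s$ and $H^{-K}$, and (\ref{equ:E2}) follows.
\end{proof}

The hypothesis $m>1$ allows us to take $s=m-1$ in (\ref{equ:E2}). This has two consequences.

\begin{lemm}\label{lemm:solve}
Let $g\in L^2$ with $\WF(g)\subset\{F\geq2\}$. There is $u_1\in L^2$ with $\WF(u_1)\subset\{F>0\}$ and $Pu_1-g\in H^1$.
\end{lemm}
\begin{proof}
By (\ref{equ:E2}), $|\langle f,B_2g\rangle|\leq C(\|B_1Pf\|_0+\|f\|_{-1})$ for smooth $f$. The Hahn--Banach theorem provides $g_1\in L^2$ and $g_2\in H^1$ such that $\langle f,B_2g\rangle=\langle B_1Pf,g_1\rangle+\langle f,g_2\rangle$ for all $f$. This means that $B_2g=PB_1g_1+g_2$. Since $B_2g-g$ is smooth, we can take $u_1=B_1g_1$.
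\end{proof}

\begin{lemm}\label{lemm:reg}
Let $u\in D(\bar P)$, and assume that $Pu$ is microlocally in $H^1$ on $\{F\geq-1\}$. Then $u$ is microlocally in $H^{m-1/2}$ on $\{F\geq0\}$.
\end{lemm}
\begin{proof}
Let $f_k$ be smooth with $f_k\to u$ and $Pf_k\to Pu$ in $L^2$. By (\ref{equ:E2}), $B_{-1}f_k\to B_{-1}u$ in $H^{m-1}$.

We apply (\ref{equ:E1}) with $j=-1$, $\sigma=m/2$ and $\tau=1/2$, so that $s=m-1/2$. For fixed $\ve>0$ the operator $A_\ve$ has order $\mu$, hence $A_\ve Pf_k\to A_\ve Pu$ in $H^{-\mu}$. Therefore (\ref{equ:E1}) holds for $u$. By the assumption on $Pu$, its right-hand side stays bounded as $\ve\to0$. Thus $A_0u\in H^\mu$, and $A_0$ is elliptic of order $m/2$ on $\{F\geq0\}$.
\end{proof}

\subsection{Quantum incompleteness}

We use the following result (\cite{Ho}, Theorem 26.1.5). Let $I$ be a compact interval of a null bicharacteristic which projects injectively to $S$, and let $s\in\R$. There is a distribution $U$, belonging to $H^{s'}$ for all $s'<s$, such that $\WF(U)$ is the cone over $I$, $\WF(PU)$ is the cone over the two end points, and $U$ is not microlocally in $H^s$ at any point of $I$.

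Take $z\in M\cap\{F=0\}$. Let $I$ be the part of its orbit where $-2\leq F\leq3$, and let $s=m-1/2$. Since $U\in H^{m-1}$, the distribution $g=-[P,B_3]U$ is in $L^2$, and $\WF(g)\subset\{2<F<3\}$. With $u_1$ given by Lemma \ref{lemm:solve}, put
\[ u_z=(B_{-1}-B_3)U-u_1\in L^2. \]
As $(B_{-1}-B_3)PU$ is smooth, we get
\[ Pu_z-[P,B_{-1}]U\in H^1 .\]
Here $[P,B_{-1}]U$ is in $L^2$ and has its wave front set in $\{F<-1\}$. So $u_z\in D(P^\star)$, and $Pu_z$ is microlocally in $H^1$ on $\{F\geq-1\}$.

Near $\{F=0\}$, $u_z$ coincides microlocally with $U$. It is therefore not in $H^{m-1/2}$ at $z$, and it is smooth at the other points of $\{F=0\}$. By Lemma \ref{lemm:reg}, no non-trivial linear combination of the $u_z$ lies in $D(\bar P)$. The set $M\cap\{F=0\}$ is a manifold of dimension $2n-3\geq1$, hence infinite. This proves Theorem \ref{theo:trap}.\hfill$\square$

\section{Closed null orbits in dimension at least 3}\label{sec:closing}

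\subsection{Main result}

Let $\Mr$ be the open subset of $M$ where the Hessian $\pa_\xi^2p$ is invertible. By Euler's identity $\pa_\xi^2p\cdot\xi=(m-1)v$, we have $v\neq0$ on $\Mr$, so $\pi:\Mr\to X$ is a submersion.

Call $p$ {\it regular} if $dp\neq0$ on $M$ and every non-constant orbit segment in $M$ meets $\Mr$. This is automatic for a non-degenerate quadratic form, since then $\Mr=M$. The general case is proved in the Appendix:

\begin{lemm}\label{lemm:gen}
For every $n\geq2$, regular symbols are $C^\infty$-dense in $\cS$.
\end{lemm}

An open arc $\gamma(I)$ of a closed curve $\gamma$ in $M$ is called {\it simple} if it lies in $\Mr$, if $\pi\circ\gamma$ is injective on $I$, and if $\pi(\gamma(I))$ is disjoint from the projection of the rest of $\gamma$.

\begin{theo}\label{theo:closing}
Let $n\geq3$. Assume that $p$ is regular, that $M$ is non-empty, and that $W$ has no zero on $M$. Then $p$ is a limit in $\cS$ of symbols whose reduced flow has a closed orbit in the characteristic set, containing a simple arc.
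\end{theo}

A {\it path} is a smooth curve $\gamma$ in $M$ such that $d\pi(\dot\gamma)=v$. Its {\it defect} $\dot\gamma-W$ is a vertical vector tangent to $M$. We view it as a covector on $X$, which annihilates $v$. An {\it $\ve$-path} is a path whose defect has norm $<\ve$. We will build a closed $\ve$-path whose defect is supported in simple arcs, and then turn it into an orbit.

\subsection{Perturbations along a simple arc}\label{ss:tube}

Let $\gamma(t)=(x(t),\xi(t))$ be a closed path and $\gamma(I)$ a simple arc. Let $\zeta(t)$ be a covector at $x(t)$ annihilating $v$, and $D(t)$ a quadratic form on $T_{x(t)}X/\R v$. Both are assumed smooth and compactly supported in $I$.

Use the Riemannian tubular coordinates $(t,y)$ along $x(I)$, where $y$ is a normal vector. Choose a symbol $\beta$ of degree $m$ over the tube, with $\beta(\gamma(t))=1$ and $|\beta|\leq2^m$ on $S$. In case ($\Psi$) take $\beta=|\xi|^m$. In case (D) take $\beta=\langle\xi,Y(x)\rangle^m$, where the vector field $Y$ extends the unit vector dual to $\xi(t)$. With a fixed cut-off function $\chi$ equal to $1$ near $0$, put
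\begin{equation}\label{equ:q}
q=\chi(|y|/\delta)\Big(-\langle\zeta(t),y\rangle+\ha D(t)(y)\Big)\beta .
\end{equation}
For small $\delta$, this is an element of $\cS$ with the following properties.
\begin{enumerate}
\item It vanishes identically on the fibres above $\pi(\gamma)$. In particular $\gamma(I)$ is still a simple arc for $p+q$.
\item $H_q=\zeta\cdot\pa_\xi$ along $\gamma(I)$, and $q=0$ near the rest of $\gamma$.
\item $\|q\|_{C^1}\leq C\sup|\zeta|+O(\delta)$. Here $C$ depends only on $m$, on $\chi$ and on the Riemannian metric, while the term $O(\delta)$ depends on $\gamma$, $\zeta$ and $D$.
\end{enumerate}
The last property holds because the bracket in (\ref{equ:q}) is $O(\delta)$ in the tube. Note that $D$ may be arbitrarily large.

\subsection{Normal form}\label{ss:normal}

Let $z_0=(x_0,\xi_0)\in\Mr$. Choose coordinates $(t,r,y)\in\R\times\R\times\R^{n-2}$ centred at $x_0$, with $v(z_0)=\pa_t$ and $\xi_0=dr$.

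The map $\xi\mapsto\pa_\xi p$ is a local diffeomorphism. It sends the cone $\{p=0\}$ to a conic hypersurface of $T_xX$. By Euler's identity, the tangent space of this hypersurface at $\pa_\xi p(x,\xi)$ is $\ker\xi$. With primes denoting derivatives in $t$, the hypersurface is thus given by an equation
\begin{equation}\label{equ:L}
r'=L(t,r,y,y'),
\end{equation}
and $(t,r,y,y')$ are coordinates on $M$ near $z_0$.

The covector $\xi$ is proportional to $dr-L_{y'}dy-(L-y'L_{y'})dt$. Since the cone $\{p=0\}$ is tangent at $\xi_0$ to $\{\xi_t=0\}$, the map $\xi_y/\xi_r=-L_{y'}$ is a coordinate system on the fibres of $M$. Hence {\it the matrix $L_{y'y'}$ is invertible}.

Up to parametrization, the paths near $z_0$ are given by an arbitrary function $y(t)$ and a solution $r(t)$ of (\ref{equ:L}). The orbits of $W$ are those which also satisfy a second order equation $y''=G(t,r,y,y')$. The size of the defect is comparable to $|y''-G|$.

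Let $\dot y$ be a variation of $y$ vanishing near the initial time $t_0$, and let $r(t_0)$ be fixed. Linearizing (\ref{equ:L}), we find that the variation $\dot r$ of $r$ is
\begin{equation}\label{equ:var}
\dot r(t)=L_{y'}\dot y(t)-\int_{t_0}^te^{\int_s^tL_r}\,E(s)\dot y(s)\,ds,\qquad
E=\frac{d}{dt}L_{y'}-L_y-L_rL_{y'}.
\end{equation}
The expression $E$ is affine in $y''$, with the invertible coefficient $L_{y'y'}$. So an arbitrarily small change of $y$ in a given interval makes $E$ not identically zero on that interval.

\subsection{Bridges}

An {\it arc} in $X$ means here the image of a compact interval by a smooth map.

\begin{lemm}\label{lemm:bridge}
Let $z_0\in\Mr$ and $\ve>0$. In the chart above, there are a neighbourhood $A$ of $z_0$ and a non-empty open set $B$ with the following property. Let $a\in A$ and $b\in B$, and let $\Gamma\subset X$ be a finite union of arcs containing neither $\pi(a)$ nor $\pi(b)$. Then there is an $\ve$-path from $a$ to $b$ inside the chart, whose defect vanishes near both ends and whose projection avoids $\Gamma$.
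\end{lemm}
We call such a path a {\it bridge}. The coordinate $t$ increases strictly along it.

\medskip
\begin{proof}
{\it First step: joining $a$ to $b$.} Start from $z_0$ and solve (\ref{equ:L}) together with $y''=G+\eta(t)$ on a short interval. Here $\eta$ is small, supported in the interior of the interval, and chosen so that $E\not\equiv0$. We obtain an $\ve/2$-path from $z_0$ to a point $z_1$. By (\ref{equ:var}), there is a variation $\phi$ of $y$, supported in the interior, which changes the final value of $r$ at first order.

Let $a$ and $b$ be close to $z_0$ and $z_1$, and denote their $t$-coordinates by $t_a$ and $t_b$. Using fixed cut-off functions, modify $y$ so that it agrees with the orbit of $a$ near $t_a$ and with the orbit of $b$ near $t_b$. This modification tends to $0$ in $C^\infty$ as $(a,b)\to(z_0,z_1)$. Solve (\ref{equ:L}) starting from $r(a)$.

By the implicit function theorem, adding a small multiple of $\phi$ to $y$ gives $r(t_b)=r(b)$. By uniqueness for (\ref{equ:L}), the resulting path is an orbit near each end. We choose $A$ and $B$ so small that it is always an $\ve$-path, and that $\phi$ still changes $r(t_b)$ at first order.

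{\it Second step: avoiding $\Gamma$.} Choose $t_a<t_1<t_2<t_b$ so that the projection of the path misses $\Gamma$ on $[t_a,t_1]$ and on $[t_2,t_b]$. This persists under small changes. After a small change of $y$, compensated by a multiple of $\phi$, we may assume that $E\not\equiv0$ on each of $]t_a,t_1[$ and $]t_2,t_b[$.

For $t\in[t_1,t_2]$, the triple $(\dot y(t),\dot r(t),\dot r(t_b))$ can then be prescribed freely by a variation supported in $]t_a,t_b[$. Indeed, we first prescribe $\dot y(t)$. By (\ref{equ:var}), we can then adjust $\dot r(t)$ with a variation supported in $]t_a,t_1[$, and finally $\dot r(t_b)$ with one supported in $]t_2,t_b[$.

By compactness, finitely many variations suffice for all $t\in[t_1,t_2]$. Imposing $r(t_b)=r(b)$, we obtain a family of $\ve$-paths from $a$ to $b$, indexed by a finite-dimensional manifold of parameters $\lambda$. For this family, the map $(\lambda,t)\mapsto x_\lambda(t)\in X$ is a submersion for $t$ near $[t_1,t_2]$.

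Let $c$ parametrize one of the arcs of $\Gamma$. The solutions $(\lambda,t,s)$ of $x_\lambda(t)=c(s)$ lie in a manifold of dimension $\dim\lambda+2-n<\dim\lambda$. So for almost every $\lambda$ there is no solution.
\end{proof}

\subsection{Proof of Theorem \ref{theo:closing}}

Since $W$ does not vanish on $M$, there is $T_0>0$ such that $\varphi_t(x,\xi)\neq(x,\pm\xi)$ on $M$ for $0<|t|\leq T_0$.

\begin{lemm}\label{lemm:sard}
For almost every $z\in\Mr$, we have $\pi\varphi_tz\neq\pi z$ for all $0<|t|\leq T_0$.
\end{lemm}
\begin{proof}
Assume that $z=(x,\xi)\in\Mr$ and $\varphi_tz=(x,\xi')$ with $0<|t|\leq T_0$. The covectors $\xi$ and $\xi'$ are not proportional. In a chart of $X$, consider
\[ \Phi(z,t)=\langle\xi(\varphi_tz),\ \pi\varphi_tz-\pi z\rangle . \]
At the given point, $\Phi=0$ and $\pa_t\Phi=\langle\xi',v(\varphi_tz)\rangle=0$. By (\ref{equ:conf}), $d_z\Phi=(c\xi-\xi')\circ d\pi$ for some $c>0$. This is not zero, because $\pi$ is a submersion at $z$.

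So $\{\Phi=0\}$ is a hypersurface of $M\times\R$ near $(z,t)$, and $z$ is a critical value of its projection to $M$. Countably many such hypersurfaces contain all the pairs $(z,t)$ in question, and Sard's theorem applies.
\end{proof}

Fix $\ve>0$. As $p$ is regular, each point of $M$ is sent into $\Mr$ by some $\varphi_\tau$ with $0<\tau<T_0$. By compactness, $M$ is covered by finitely many sets $\varphi_{-\tau_i}(A_i)$, where $0<\tau_i<T_0$ and each $(A_i,B_i)$ is a pair given by Lemma \ref{lemm:bridge}.

Shrink each $B_i$ so that it lies in one set of this cover. This defines a map from the finite set of indices to itself, and such a map has a cycle. After renumbering, we have pairs $(A_j,B_j)$, $j\in\Z/k\Z$, with
\[ \varphi_{\tau_{j+1}}(B_j)\subset A_{j+1}. \]

Choose $b_j\in B_j$ and put $a_{j+1}=\varphi_{\tau_{j+1}}(b_j)$. Call {\it free segments} the $k$ orbit segments from $b_j$ to $a_{j+1}$. For almost every choice of the $b_j$, the projections of the free segments pass exactly once through each of the points $\pi(a_j)$ and $\pi(b_j)$. For a segment and its own end points, this is Lemma \ref{lemm:sard}. For two different segments, it follows from Fubini's theorem, since an arc has measure zero in $X$ and $\pi$ is a submersion on $\Mr$.

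We now join $a_j$ to $b_j$ by a bridge, for one $j$ after another. For $\Gamma$ we take the projection of the previous bridges and of all free segments, with two short pieces removed: the one ending at $a_j$ and the one starting at $b_j$. By the choice of the $b_j$ and by induction, $\Gamma$ contains neither $\pi(a_j)$ nor $\pi(b_j)$. On the two removed pieces we have $t<t_{a_j}$ and $t>t_{b_j}$ respectively, apart from their end points. So the projection of the new bridge meets those of the free segments and of the previous bridges only at its two ends.

The bridges and the free segments form a smooth closed $\ve$-path $\gamma$. The interior of each bridge is a simple arc, and the defect is compactly supported in these arcs. Along each bridge we add to $p$ the symbol (\ref{equ:q}), with $\zeta$ equal to the defect and $D=0$. For small $\delta$ the supports are disjoint, and the total perturbation has norm at most $2C\ve$. The curve $\gamma$ is a closed orbit for the new symbol, and it lies in its characteristic set.\hfill$\square$

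\section{Genericity}

We now show that every regular symbol with $M\neq\emptyset$ lies in the closure of $\cT$. There are three cases. In each of them we produce an attracting zero or closed orbit for a perturbation of $p$ or of $-p$, and Lemma \ref{lemm:attr} concludes.

\subsection{The case where $W$ vanishes somewhere on $M$}

Let $z_0=(x_0,\xi_0)\in M$ be a zero of $W$. At this point $\pa_\xi p=0$ and $\pa_xp=-\kappa\xi_0$. As $dp\neq0$, we have $\kappa\neq0$, and we may assume $\kappa>0$.

Choose coordinates $(r,y)\in\R\times\R^{n-1}$ centred at $x_0$ with $\xi_0=dr$, and put $\theta=\xi_y/\xi_r$. Then $T_{z_0}M=\ker\alpha$, and $(y,\theta)$ are symplectic coordinates on this space. By (\ref{equ:conf}), the linearization of $W$ acts on $TS/TM$ by $-m\kappa$. On $TM$ it acts by $-\kappa/2+\mathcal A$, where $\mathcal A$ is a Hamiltonian matrix:
\[ \mathcal A=\begin{pmatrix}B&C\\-D&-{}^tB\end{pmatrix},\qquad C=\pa^2_{\xi_y}p(z_0),\quad D={}^tD. \]

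Adding to $p$ a small symbol which vanishes to second order at $z_0$, we make $C$ invertible. After a linear change of $y$, it is diagonal with entries $\pm1$.

Next we add $\ha\chi(|x|/\delta)\langle D'y,y\rangle\beta$, where $\beta\in\cS$ and $\beta(z_0)=1$. This symbol has norm $O(\delta)$, and it replaces $D$ by $D+D'$ without changing $B$, $C$ or $\kappa$. We can thus arrange that $D=\lambda^2C\Omega^2$, with $\Omega={\rm diag}(1,\dots,n-1)$ and $\lambda$ as large as we like.

In the coordinates $(y,\theta/\lambda)$, the matrix $\mathcal A/\lambda$ tends to
\[ \begin{pmatrix}0&C\\-C\Omega^2&0\end{pmatrix} \]
as $\lambda\to\infty$. The eigenvalues of the limit are $\pm i,\dots,\pm(n-1)i$, and they are simple. The spectrum of a real Hamiltonian matrix is symmetric about the imaginary axis. So the spectrum of $\mathcal A$ is purely imaginary for large $\lambda$, and $z_0$ is attracting.

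\subsection{The case where $W$ has no zero on $M$ and $n\geq3$}

By Theorem \ref{theo:closing}, we may assume that there is a closed orbit $\gamma\subset M$ with a simple arc $\gamma(I)$. We will achieve (\ref{equ:crit}).

{\it First step: the growth rate.} Use (\ref{equ:q}) with $D=0$ and $\zeta=\psi(t)\xi(t)$, where $\psi$ is small. Then $H_q$ is radial along $\gamma$. So $\gamma$ remains an orbit, and $\rho$ changes by $\int\psi\,dt$. We may therefore assume $\rho\neq0$, and then $\rho>0$ by changing the sign of $p$.

{\it Second step: the return map.} Use (\ref{equ:q}) with $\zeta=0$. Then $dq=0$ along $\gamma$, so $\gamma$, $\rho$ and the spaces $N_t$ do not change. Whatever $D$ is, the perturbation has norm $O(\delta)$.

For $t\in I$, the vertical vectors tangent to $M$ form a Lagrangian subspace $V_t$ of $N_t$, and $d\pi$ identifies $N_t/V_t$ with $\ker\xi(t)/\R v$. The perturbation adds to the linearized flow on $N_t$ the Hamiltonian field of the quadratic form induced by $\ha D(t)$ on $N_t/V_t$. This quadratic form is arbitrary.

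For a Lagrangian subspace $\Lambda$ of $N_0$, let $G(\Lambda)$ be the group of symplectic maps fixing each vector of $\Lambda$. Its elements are the time one flows of the quadratic forms on $N_0/\Lambda$. Take $t_1<\dots<t_{10}$ in $I$, and put $\Lambda_j=(d\varphi_{t_j})^{-1}V_{t_j}$. Letting $D(t)$ approach a sum of Dirac masses at the $t_j$, we can make the new symplectic return map as close as we like to any element of
\[ R\,G(\Lambda_{10})\cdots G(\Lambda_1). \]

In the coordinates of Section \ref{ss:normal}, a vertical variation $(\dot y,\dot y')=(0,e)$ satisfies $\dot y=se+O(s^2)$ after a short time $s$. So consecutive $\Lambda_j$ are transverse if the $t_j$ are close together. By the next lemma, the new return map can be made arbitrarily close to the identity. Then (\ref{equ:crit}) holds.

\begin{lemm}
If $\Lambda_j$ is transverse to $\Lambda_{j+1}$ for $1\leq j\leq9$, then $G(\Lambda_{10})\cdots G(\Lambda_1)$ is the whole symplectic group.
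\end{lemm}
\begin{proof}
The group $G(\Lambda_2)$ acts transitively on the Lagrangian subspaces transverse to $\Lambda_2$. So $\Lambda_3=s\Lambda_1$ for some $s\in G(\Lambda_2)$. Replacing $\Lambda_j$ by $s^{-1}\Lambda_j$ for all $j\geq3$ preserves the transversality, and multiplies the product set on the left by $s^{-1}$. We can thus assume $\Lambda_3=\Lambda_1$. In the same way we can assume $\Lambda_4=\Lambda_2$, and so on.

In a suitable symplectic basis, $G(\Lambda_1)$ and $G(\Lambda_2)$ are the groups of upper and of lower block triangular symplectic matrices with identity diagonal blocks. Every real symplectic matrix is a product of at most $9$ such matrices \cite{JTZ}.
\end{proof}

\subsection{The case where $W$ has no zero on $M$ and $n=2$}

Here we adapt the argument of \cite{CLB} for Lorentzian tori. Let $\bar M$ be $M$ in case ($\Psi$), and the quotient of $M$ by $\xi\mapsto-\xi$ in case (D). The orbits define a foliation of the closed surface $\bar M$, whose components are therefore tori or Klein bottles.

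Near a point of $\Mr$, the surface $\bar M$ is the graph of a field of covector directions over a disc of $X$. The leaves project to the curves tangent to the kernel of this field. Any small modification of the field, supported in the disc, is induced by a small change of $p$ which leaves the rest of $\bar M$ and of its foliation unchanged. In case ($\Psi$) this is clear. In case (D), the direction is a simple root of $p(x,\cdot)$, so $p=\ell p_1$ over the disc, with $\ell$ linear in $\xi$ and $p_1\neq0$ at the root. It suffices to modify $\ell$.

Suppose that the foliation has no closed leaf, and consider one component of $\bar M$. By the theorems of Kneser \cite{Kn} and Denjoy, it is a torus, and the foliation is the suspension of a minimal circle diffeomorphism $f_0$. Rotate the tangent lines by the angle $\lambda\chi$, where $\chi\geq0$ is a non-zero function supported in a disc as above.

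Every leaf crosses $\{\chi>0\}$ within a bounded number $k$ of returns. For small $\lambda>0$ and a suitable orientation, the lifts of the return maps therefore satisfy $f_\lambda^k>f_0^k$. As the rotation number of $f_0$ is irrational, that of $f_\lambda$ is strictly larger (\cite{KH}, Section 11.1). By continuity, it is rational for arbitrarily small $\lambda$. This gives a closed leaf, which crosses the disc.

In all cases we now have a closed leaf through a point of $\Mr$. A further small modification near this point makes its holonomy hyperbolic. The leaf lifts to a closed orbit in $M$, and $\rho\neq0$ by Section \ref{ss:attr}. Since $N_0=0$, this orbit is attracting for $p$ or for $-p$.

\subsection{Proof of Theorem \ref{theo:main} and Corollary \ref{coro:main}}

Let $p$ be non-elliptic. After a small perturbation, $p$ has a zero on $S$ at which $dp\neq0$, and then $M\neq\emptyset$ for all nearby symbols. By Lemma \ref{lemm:gen} and the three cases above, $p$ lies in the closure of $\cT$. The non-elliptic symbols form a closed set, which contains $\cT$ by Lemma \ref{lemm:open}. Theorem \ref{theo:main} now follows from Lemma \ref{lemm:open} and Theorem \ref{theo:trap}.

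For part 1 of the corollary, take the union of $\cT$ and of the open set of elliptic symbols. Part 2 holds because every neighbourhood of a non-elliptic symbol meets $\cT$.\hfill$\square$

\begin{rem}\label{rem:sharp}
{\rm In case ($\Psi$) with $n\geq3$, the set $\cT$ is not $C^2$-dense among non-elliptic symbols. Chaidez \cite{Ch} constructs a closed hypersurface in a Darboux chart of dimension $2n-1$ whose characteristic foliation is topologically transitive, and remains so after any $C^2$-small perturbation. Place it in $S$, and write it as the regular zero set of a symbol $p$. The leaves are the orbits of $W$. A trap for $\pm p$ would prevent orbits from crossing $\{F=0\}$ in one of the two directions, which contradicts transitivity. So no symbol $C^2$-close to $p$ lies in $\cT$. Whether the corresponding operators are ESA is not decided by this argument.}
\end{rem}

\section{Lorentzian Laplacians}

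\subsection{Proof of Theorem \ref{theo:lor}}

Consider case (D) with $m=2$. The map sending a metric $g$ to its dual metric $p=g^\star$ is a homeomorphism, for the $C^1$ topologies, from the metrics of a given indefinite signature onto an open subset of $\cS$. This subset consists of non-elliptic symbols. By Theorem \ref{theo:main}, the metrics with $g^\star\in\cT$ form an open and dense set.

The definition of $\cT$ does not involve the density on $X$. So Theorem \ref{theo:trap} applies to $\Box_g$ acting on $L^2(X,d{\rm vol}_g)$. This operator has real coefficients, hence equal deficiency indices, and their sum is infinite.

The region $\{F>0,~w>w_0\}$ of Section \ref{ss:class} contains points where $p=0$ and $dp\neq0$. So $p$ takes positive, negative and zero values in it, and there are incomplete geodesics of the three causal types.\hfill$\square$

\subsection{An example}

On $(\R/2\pi\Z)^n$, with coordinates $(t,r,y)$, consider the dual Lorentzian metric
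\[ p_\ve=2\xi_t\xi_r+|\xi_y|^2+\ve\Big(-\sin r+\sum_j(1-\cos y_j)\Big)\xi_r^2,\qquad\ve>0. \]
The circle $\{r=0,~y=0,~\xi=dr\}$ is a closed orbit in $M$, on which $\kappa=\ve$. With $\theta=\xi_y/\xi_r$, the linearized flow on $N$ is the damped oscillator
\[ dy/ds=2\theta,\qquad d\theta/ds=-\ve y-\ve\theta . \]
So this orbit is attracting. As $\ve\to0$, we see that the flat torus is a $C^\infty$ limit of metrics which are stably incomplete, both classically and quantum mechanically.

\section{Further questions}

Our method leaves the following problems untouched.
\begin{enumerate}
\item Does Theorem \ref{theo:lor} hold in the $C^\infty$ topology for $n\geq3$? Only Theorem \ref{theo:closing} prevents us from reaching $C^{1,a}$ for all $a<1$.
\item Can failure of ESA be stable in the absence of any trap? Test cases are the symbols of Remark \ref{rem:sharp}, and small perturbations of $-dt^2+g_Y$ on $S^1\times Y$ with $Y$ negatively curved.
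\item Is there a $C^1$-dense set of Lorentzian metrics for which almost every null geodesic is incomplete?
\end{enumerate}

\appendix
\section{Appendix: Regular symbols are dense}

We prove Lemma \ref{lemm:gen}. The jets of order $2n+1$ of elements of $\cS$ form a vector bundle $J$ over $S$. By compactness, some finite-dimensional subspace $\mathcal E\subset\cS$ maps onto every fibre of $J$.

Recall that $\dim S=2n-1$, and let $Y\subset J$ be a countable union of submanifolds. By parametric transversality, for almost every $e\in\mathcal E$, the jet of $p+e$ misses $Y$ if $Y$ has codimension $\geq2n$. It meets $Y$ at countably many points at most if $Y$ has codimension $\geq2n-1$. We apply this to three families of conditions, written in charts.

Put $\mathsf H=\pa_\xi^2p$. Euler's identities read $\mathsf H\xi=(m-1)\pa_\xi p$ and $\langle\mathsf H\xi,\xi\rangle=m(m-1)p$. At a given point $(x_0,\xi_0)$, the symmetric matrix $\mathsf H$ and the covector $\pa_xp$ can be prescribed freely. Indeed, let $\ell$ be a linear form with $\ell(\xi_0)=1$. The map sending a quadratic form $Q$ to the Hessian of $\ell^{m-2}Q$ at $\xi_0$ is injective by Euler's identities, hence bijective. The terms $(x-x_0)_i\ell^m$ then adjust $\pa_xp$.

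\medskip
{\it 1. Critical points.} The condition $dp=0$ means $\mathsf H\xi=0$ and $\pa_xp=0$. It has codimension $2n$. So generically $dp\neq0$ on $M$.

\medskip
{\it 2. Segments on which $\pa_\xi p$ vanishes.} Along such a segment $x$ is constant. Differentiating $\pa_\xi p=0$ gives $\mathsf H\,\pa_xp=0$. The conditions $\mathsf H\xi=0$, $\dim\ker\mathsf H=c$ and $\pa_xp\in\ker\mathsf H$ together have codimension
\[ n+\frac{c(c-1)}2+(n-c)=2n+\frac{c(c-3)}2\geq2n-1 . \]
Generically they hold at countably many points of $S$ at most. So every non-constant orbit segment contains a subsegment on which $\pa_\xi p\neq0$.

\medskip
{\it 3. Segments on which $\pa_\xi p\neq0$ and $\det\mathsf H=0$.} After shortening the segment, $\mathsf H$ has constant rank $d<n$ on it, and a fixed principal $d\times d$ minor of $\mathsf H$ is invertible. Let $f(\mathsf H)$ be the first diagonal entry of the corresponding Schur complement. It vanishes on the matrices of rank $d$. At such a matrix, its differential is $\dot{\mathsf H}\mapsto\langle\dot{\mathsf H}\nu,\nu\rangle$ for a non-zero $\nu\in\ker\mathsf H$. At a point $(x_0,\xi_0)$ of the segment we have
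\[ H_p^j\,f(\mathsf H)=0,\qquad j=0,\dots,2n-1 . \]
We claim that these $2n$ functions of the jet have independent differentials wherever $\mathsf H$ has rank $d$ and $\pa_\xi p\neq0$.

Since $\mathsf H\xi_0\neq0$, the vector $\nu$ is not proportional to $\xi_0$. So there is a symbol $\beta(\xi)$ of degree $m$ with $\beta(\xi_0)=0$ and $\langle\beta''(\xi_0)\nu,\nu\rangle=1$. Let $t(x)$ be an affine function with $t(x_0)=0$ and $dt(\pa_\xi p)=1$. Vary $p$ in the direction $t^j\beta$, and let $s$ be the time along the bicharacteristic from $(x_0,\xi_0)$.

Both $t$ and $\beta$ are $O(s)$ on this curve, so $H_{t^j\beta}=O(s^j)$, and the curve varies by $O(s^{j+1})$. The Hessian along it varies by $s^j\beta''(\xi_0)+O(s^{j+1})$. Hence $f(\mathsf H)$ varies by $s^j+O(s^{j+1})$. This triangular structure proves the claim.

These conditions therefore have codimension $2n$, and generically there is no such segment. Together, 1, 2 and 3 show that $p+e$ is regular for almost every $e\in\mathcal E$.\hfill$\square$

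\end{document}
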